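\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\df}{\mathop{\rm def}\nolimits}
\newcommand{\diag}{\mathop{\rm diag}\nolimits}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Alt}{\mathsf{Alt}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\tree}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\Ops}{\mathcal L}
\newcommand{\Pol}{\mathcal F}
\newcommand{\I}{\mathcal I}

\title{Branch groups with Kazhdan's property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Branch groups with Kazhdan's property (T) are constructed in two
independent ways. The first gives an explicit automaton with $180$
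states whose group has property (T) and is equal to its own
permutational wreath product with an alternating group. The second
gives, for every prime $p$, a just-infinite branch $p$-group of
automorphisms of the $p$-ary tree with property (T). In addition, we
show that every countable residually finite group embeds in a branch
group with property (T), and that every group with a
Golod--Shafarevich presentation has a branch quotient.
\end{abstract}

\section{Introduction}

Branch groups entered group theory through examples generated by
finite automata, such as the infinite torsion groups of
Grigorchuk~\cite{Gri80} and of Gupta and Sidki~\cite{GS83}. They
later turned out to form one of the three types of just-infinite
groups~\cite{Wil71,Gri00}. The other two types are built from simple
groups and from hereditarily just-infinite groups, and both contain
groups with Kazhdan's property~(T): some simple Kac--Moody
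groups~\cite{CR09} in one case, and $SL_3(\Z)$ in the other. The
question whether a branch group can have property~(T) appears among
the open problems in the survey of Bartholdi, Grigorchuk and
\v{S}uni\'c~\cite{BGS03}. To our knowledge it has remained open.

Bondarenko, Grigorchuk, Kravchenko, Muntyan, Nekrashevych, Savchuk
and \v{S}uni\'c, in their work on $3$-state automata~\cite{BGK06},
single out branch structure as a central theme in the theory of
automaton groups, and name the construction of expanders as a
prospective application. The second direction has been successful.
Glasner and Mozes~\cite{GM05} realized arithmetic lattices, some with
property~(T), by bireversible automata. Bondarenko, Grigorchuk and
Vdovina~\cite{BGV26} obtained Ramanujan graphs from automata. Very
recently Kharlampovich and Vdovina proved that the Schreier graphs of
the Bellaterra automaton are Ramanujan~\cite{KV26a} and that those of
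the Aleshin automaton are expanders~\cite{KV26b} (these are the
automata $846$ and $2240$ of~\cite{BGK06}). All these groups are
linear, and none of them is branch.

The familiar branch automaton groups lie at the opposite extreme.
Groups of bounded automata are amenable~\cite{BKN10}, and an
automaton in which a trivial state can be reached from every state
never gives expanders~\cite{DR25}. It is known that a branch group
can contain a non-abelian free group~\cite{SW03}, can be torsion and
non-amenable~\cite{KS24}, and can have Serre's
property~(FA)~\cite{DG08}. A contracting self-similar group with
property~FW, another consequence of~(T), was recently found
in~\cite{MNZ26}; that group is amenable.

In this article we answer the question positively, both for automaton
groups and for torsion groups. As in~\cite{BGK06}, the permuting
group in a wreath product is written on the left.

\begin{theorem}\label{thm:automaton}
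Let $p\geq17$ be a prime and let $X=\Fp^5$. There is an invertible
automaton with $10(p+1)$ states over $X$ whose group $G$ has property
\textup{(T)} and satisfies
\[ G=\Alt(X)\wr G. \]
In particular, $G$ is a just-infinite, self-replicating, regular
branch group.
\end{theorem}

The automaton is written out in Section~\ref{sec:def}. Rozenman,
Shalev and Wigderson~\cite{RSW06} made iterated wreath products of
alternating groups into expanders by constructing a new generating
set on each level. Theorem~\ref{thm:automaton} provides one
generating set for all levels. Further, Ershov and
Jaikin-Zapirain~\cite{EJ10} found a profinite group with two finitely
generated dense subgroups, one amenable and one with property~(T),
and Kionke and Schesler~\cite{KS23} showed that the profinite
completion does not determine amenability. We obtain a common
strengthening of these two statements.

\begin{cor}\label{cor:profinite}
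Let $G$ be the group from Theorem~\ref{thm:automaton}.
\begin{enumerate}
\item[$(i)$] The Cayley graphs of the groups
$\Alt(X)\wr\dots\wr\Alt(X)$ with respect to the states of the
automaton form a family of expanders. So do the Schreier graphs of
$G$ on the levels of the tree.
\item[$(ii)$] There is an amenable automaton group whose profinite
completion is isomorphic to that of $G$.
\end{enumerate}
\end{cor}

The second construction gives groups of Burnside type, and works on
the binary tree. A $p$-group is a group in which the order of every
element is a power of $p$.

\begin{theorem}\label{thm:torsion}
For every prime $p$ there is a finitely generated just-infinite
$p$-group with property \textup{(T)} that acts as a branch group on
the $p$-ary rooted tree.
\end{theorem}

This is deduced from a general result. Groups of positive weighted
deficiency are defined in Section~\ref{sec:weights}. They include all
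groups given by a presentation that satisfies the Golod--Shafarevich
inequality. Ershov and Jaikin-Zapirain~\cite{EJ13} proved that they
have hereditarily just-infinite quotients. We prove the counterpart
for branch groups.

\begin{theorem}\label{thm:GS}
Every group of positive weighted deficiency with respect to a prime
$p$ maps onto a just-infinite $p$-group that acts as a branch group
on the $p$-ary rooted tree.
\end{theorem}

Finally, Kionke and Schesler~\cite{KS24} embedded every finitely
generated residually finite group in a finitely generated branch
group. The ambient group can be chosen to have property~(T).

\begin{theorem}\label{thm:embedding}
Every countable residually finite group embeds in a just-infinite
branch group with property \textup{(T)}.
\end{theorem}

Several of the tools are borrowed. Property (T) is verified by the
method of angles between subgroups, due to Dymara and
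Januszkiewicz~\cite{DJ02} and to Ershov and
Jaikin-Zapirain~\cite{EJ10}. Caprace and Kassabov~\cite{CK23}, and
then Bartholdi and Kassabov~\cite{BK23}, applied it to groups
generated by polynomial transvections, and the groups in
Theorems~\ref{thm:automaton} and~\ref{thm:embedding} are of this
kind. What is new there is the choice of operations on sequences,
which makes the group decompose as a wreath product.
Golod--Shafarevich groups with property~(T) were discovered by
Ershov~\cite{Ers08}, and the calculus of weighted presentations comes
from~\cite{EJ11,EJ13}. The new steps toward Theorem~\ref{thm:GS} are
Propositions~\ref{prop:split} and~\ref{prop:quotient}.

We do not claim that the groups in Theorem~\ref{thm:torsion} are
self-similar, and we do not know if an automaton over a $2$-letter
alphabet can generate a branch group with property~(T).

Sections~\ref{sec:trees} and~\ref{sec:T} contain the background on
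branch groups and on property~(T). Section~\ref{sec:def} defines the
groups of transvections and the automaton, and
Section~\ref{sec:weights} introduces weighted presentations. The
theorems are proved in the last two sections, which are independent
of each other.

\section{Rooted tree automorphisms and branch groups}
\label{sec:trees}

Groups act on the left, and $[g,h]=g^{-1}h^{-1}gh$.

Let $X_0,X_1,\dots$ be finite alphabets with at least two letters
each. They define a rooted tree $\tree$ whose level $n$ is
$X_0\times\dots\times X_{n-1}$ and whose boundary is $\prod_nX_n$.
Let $\tree_n$ be the tree defined by $X_n,X_{n+1},\dots$. An
automorphism $g$ of $\tree$ acts by
\[ g(xw)=\alpha_g(x)\,g_x(w), \qquad x\in X_0, \]
where $\alpha_g\in\Sym(X_0)$ is its \emph{root permutation} and the
$g_x\in\Aut(\tree_1)$ are its \emph{sections}. It is \emph{rooted} if
all its sections are trivial. For $A\leq\Sym(X_0)$ and
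$H\leq\Aut(\tree_1)$, the group $A\wr H=A\ltimes H^{X_0}$ consists of
all automorphisms with root permutation in $A$ and sections in $H$.

For $G\leq\Aut(\tree)$, denote by $\St_G(n)$ the pointwise stabilizer
of level $n$. The \emph{rigid stabilizer} of a vertex $v$ consists of
the elements of $G$ that move only vertices below $v$.

\begin{definition}
A group $G\leq\Aut(\tree)$ is a \emph{branch group} if, for every
$n$, it is transitive on level $n$ and the product of the rigid
stabilizers of the vertices of level $n$ has finite index in $G$.
\end{definition}

Suppose that all alphabets are equal to $X$. An invertible
\emph{automaton} over $X$ can be viewed as a finite set of
automorphisms, called states, that is closed under taking sections.
The group $G$ that they generate is an \emph{automaton group}. If
$G=A\wr G$ with $A$ transitive, then $G$ is self-replicating (the
sections at a vertex of the elements fixing it fill up $G$) and
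regular branch over itself (it contains $G^X$).

An infinite group is \emph{just-infinite} if all its nontrivial
normal subgroups have finite index. The following fact is standard;
compare~\cite{Neu86,Gri00}.

\begin{prop}\label{prop:layered}
Let $G_n\leq\Aut(\tree_n)$, $n\geq0$, be perfect groups such that
$G_n=A_n\wr G_{n+1}$, where $A_n\leq\Sym(X_n)$ is transitive. Then
$G_0$ is a just-infinite branch group, and its profinite completion
is the inverse limit of the groups $A_0\wr\dots\wr A_n$.
\end{prop}

\begin{proof}
The group $G_0$ is level transitive. The rigid stabilizer of each
vertex of level $n$ is a copy of $G_n$, and $\St_{G_0}(n)$ is the
product of these copies. Let $N$ be a normal subgroup, and let
$g\in N$ move a vertex $v$ of level $n$. For $h,k$ in the rigid
stabilizer of $v$, the element $g^{-1}h^{-1}g$ commutes with $h$ and
$k$, so $[h,k]=[[g,h],k]\in N$. Since $G_n$ is perfect, $N$ contains
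this rigid stabilizer, and therefore contains $\St_{G_0}(n)$. All
claims follow.
\end{proof}

We also use the trichotomy mentioned in the introduction, in the
following form.

\begin{theorem}[\cite{Gri00}, based on \cite{Wil71}]
\label{thm:trichotomy}
A finitely generated just-infinite group that is not isomorphic to a
branch group has a normal subgroup of finite index of the form
$L_1\times\dots\times L_m$, where each $L_i$ is infinite simple or
hereditarily just-infinite. In both cases every normal subgroup of
finite index in $L_i$ is just-infinite.
\end{theorem}

\section{Property (T) and expanders}\label{sec:T}

A group generated by a finite set $S$ has \emph{property (T)} if
there is $\kappa>0$ such that, in every unitary representation
without nonzero invariant vectors, every unit vector is moved by at
least $\kappa$ by some element of $S$. The property does not depend
on $S$ and passes to quotients. By an observation of Margulis, the
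Schreier graphs of the finite transitive actions of such a group are
expanders.

Both constructions rely on the following version of the criterion
from~\cite{DJ02,EJ10}. We include its proof.

\begin{prop}[Angle criterion]\label{prop:angle}
Let $G$ be generated by finite elementary abelian $p$-subgroups
$Y_1,\dots,Y_d$, and let $\rho\geq1$ be an integer. Suppose that, for
all $i\neq j$,
\begin{enumerate}
\item[$(i)$] the group $H_{ij}=\langle Y_i,Y_j\rangle$ is nilpotent
of class at most $2$;
\item[$(ii)$] for every character $\chi$ of $[H_{ij},H_{ij}]$, the
bilinear form $\chi([a,b])$ on $Y_i\times Y_j$ is trivial or has rank
at least $\rho$ (for $\rho=1$ this always holds).
\end{enumerate}
If $(d-1)p^{-\rho/2}<1$, then $G$ has property \textup{(T)}.
\end{prop}

\begin{proof}
Put $\varepsilon=p^{-\rho/2}$ and fix a unitary representation of
$G$. Let $\Pi_i$ be the average of the elements of $Y_i$, which is
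the orthogonal projection onto the $Y_i$-invariant vectors. Put
$Q_i=1-\Pi_i$ and $\Delta=\sum_iQ_i$.

The group $H_{ij}$ is finite, so the restriction of the
representation to it is a direct sum of irreducible ones. Consider a
nontrivial irreducible summand. The central subgroup
$[H_{ij},H_{ij}]$ acts on it by a character $\chi$. If the form
$\chi([a,b])$ is trivial, then $\Pi_i$ and $\Pi_j$ commute, and their
product projects onto the $H_{ij}$-invariant vectors, so it is $0$.
Otherwise the elements $b\in Y_j$ for which $\chi([\,\cdot\,,b])$ is
trivial form a subgroup of index at least $p^\rho$. Any other $b$
sends $Y_i$-invariant vectors to eigenvectors of $Y_i$ with a
nontrivial character, so $\Pi_ib\Pi_i=0$. Averaging over $b$ gives
$\|\Pi_i\Pi_j\Pi_i\|\leq p^{-\rho}$. In both cases
$\|\Pi_i+\Pi_j\|\leq1+\|\Pi_i\Pi_j\|\leq1+\varepsilon$, that is,
$Q_i+Q_j\geq1-\varepsilon$ on this summand. On trivial summands
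$Q_i+Q_j=0$.

Thus $(Q_i+Q_j)^2\geq(1-\varepsilon)(Q_i+Q_j)$ on the whole space,
and
\[
 \Delta^2=\sum_{i<j}(Q_i+Q_j)^2-(d-2)\Delta
 \geq\bigl(1-(d-1)\varepsilon\bigr)\Delta .
\]
The kernel of $\Delta$ is the space of $G$-invariant vectors. If it
is zero, then $\sum_i\|Q_iv\|^2\geq1-(d-1)\varepsilon$ for every unit
vector $v$. Since $\|Q_iv\|\leq\max_{a\in Y_i}\|av-v\|$, the group
has property~(T).
\end{proof}

\section{Definition of the groups of transvections}\label{sec:def}

Fix a prime $p\geq17$ and a sequence of positive integers
$\mathbf m=(m_n)_{n\geq0}$. Put $I_n=\{n\}\times\Z/m_n\Z$, and let
$V=\prod_n\Fp^{I_n}$ be the algebra of all $\Fp$-valued functions on
$\bigcup_nI_n$, with the pointwise product $xy$. Denote by $e$ its
unit and by $\delta$ the indicator function of $(0,0)$. A map
$V^r\to V$ is \emph{causal} if, for every $n$, the restriction of its
value to $I_n$ depends only on the restrictions of the arguments to
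$I_0\cup\dots\cup I_n$.

We use three causal linear operators on $V$: a delay, a running sum
and a rotation. They are given by
\begin{gather*}
 (Sx)_{(n,k)}=
 \begin{cases}
  x_{(n-1,0)},& n\geq1,\ k=0,\\
  0,&\text{otherwise},
 \end{cases}\\
 (Px)_{(n,k)}=\sum_{l=0}^nx_{(l,0)},\qquad
 (Cx)_{(n,k)}=x_{(n,k-1)}.
\end{gather*}
A \emph{level operator} is a linear operator that acts on each factor
$\Fp^{I_n}$ separately, as $C$ does. Fix a finite, possibly empty,
set $\Lambda$ of level operators, and put
$\Ops=\{S,P,C\}\cup\Lambda$. Let $E$ be the linear span of the maps
$V\times V\to V$ that send $(x,y)$ to
\[ e,\qquad\delta,\qquad x,\qquad xy,\qquad Lx\quad(L\in\Ops). \]
The space $E$ is finite. Each of its elements is causal, and is
affine in either variable when the other one is fixed.

Let $X_n=(\Fp^{I_n})^5$. The boundary of the corresponding tree is
$V^5$, and we write its points as $(x_i)_{i\in\Z/5\Z}$. If
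$h\colon V^5\to V$ is causal and does not depend on $x_i$, the
\emph{transvection} $\tau_i(h)$ replaces $x_i$ by $x_i+h$ and keeps
the other four coordinates. It is an automorphism of the tree, and
$\tau_i(h)\tau_i(h')=\tau_i(h+h')$.

\begin{definition}
The group $G(\mathbf m,\Lambda)$ is generated by the five finite
elementary abelian $p$-groups
\[
 Y_i=\{\tau_i(f(x_{i+1},x_{i+2})): f\in E\},\qquad i\in\Z/5\Z .
\]
\end{definition}

Let now $m_n=1$ for all $n$, and let $\Lambda$ be empty. Then $V$ is
the space of sequences over $\Fp$, all alphabets are equal to
$X=\Fp^5$, and $C$ is the identity. The group $Y_i$ is generated by
\begin{align*}
 a_i&=\tau_i(x_{i+1}),&
 c_{i,\lambda}&=\tau_i(\lambda\delta+Sx_{i+1}),\\
 b_i&=\tau_i(x_{i+1}x_{i+2}),&
 d_{i,\lambda}&=\tau_i(\lambda e+Px_{i+1}),
\end{align*}
where $\lambda\in\Fp$. These $10(p+1)$ elements are the states of an
automaton $\A_p$. On reading a letter $u=(u_j)\in X$, a state with
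index $i$ changes only $u_i$, according to the following table.

\begin{center}
\begin{tabular}{lll}
\multicolumn{3}{l}{\textbf{Automaton $\A_p$}}\\[1mm]
State & New value of $u_i$ & Section at $u$\\
\hline
$a_i$ & $u_i+u_{i+1}$ & $a_i$\\
$b_i$ & $u_i+u_{i+1}u_{i+2}$ & $b_i$\\
$c_{i,\lambda}$ & $u_i+\lambda$ & $c_{i,u_{i+1}}$\\
$d_{i,\lambda}$ & $u_i+\lambda+u_{i+1}$ & $d_{i,\lambda+u_{i+1}}$\\
\hline
\end{tabular}
\end{center}

\section{Weighted presentations}\label{sec:weights}

In this section $p$ is an arbitrary prime. The material is due to
Ershov and Jaikin-Zapirain~\cite{EJ11,EJ13}. We work with abstract
rather than pro-$p$ presentations, and prove the two facts that we
need.

Let $F$ be the free group with a finite basis $Z$. Map it into the
algebra of power series over $\Fp$ in noncommuting variables $u_z$,
$z\in Z$, by $z\mapsto1+u_z$. Choose numbers $W(z)\in(0,1)$. The
weight of a monomial $u_{z_1}\cdots u_{z_k}$ is
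$W(z_1)\cdots W(z_k)$. The weight of a series is the largest weight
of a monomial occurring in it (or $0$ for the zero series), and the
terms of that weight form its \emph{leading part}. For $f\in F$, let
$W(f)$ be the weight of $f-1$. The following properties are
immediate.
\begin{enumerate}
\item[(W1)] $W(f)<1$, $W([f,g])\leq W(f)W(g)$ and
$W(f^p)\leq W(f)^p$.
\item[(W2)] For $0<\alpha<1$, the set $F_\alpha=\{f: W(f)<\alpha\}$
is a normal subgroup of finite index in $F$, since only finitely many
monomials have weight at least $\alpha$.
\item[(W3)] If the exponent sum of $z$ in $f$ is not divisible by
$p$, then $W(f)\geq W(z)$.
\end{enumerate}
For a family $R$ of elements of $F$, possibly infinite, and for
$s\geq1$, put
\[
 W^s(R)=\sum_{r\in R}W(r)^s,\qquad
 \df_s(Z,R)=W^s(Z)-1-W^s(R).
\]

\begin{definition}
A group has \emph{positive weighted deficiency} with respect to $p$
if it has a presentation $\langle Z\mid R\rangle$ such that
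$\df_1(Z,R)>0$ for some choice of weights.
\end{definition}

When all generators have the same weight, this is the
Golod--Shafarevich inequality.

For a nonzero homomorphism $\varphi\colon F\to\Fp$, put
\[ \mu(\varphi)=\min\{W(z): z\in Z,\ \varphi(z)\neq0\}. \]
By (W3), $\varphi$ vanishes on all elements of weight less than
$\mu(\varphi)$. Put also $\sigma(\mu)=1+\mu+\dots+\mu^{p-1}$.

\begin{prop}[Weighted Schreier formula]\label{prop:schreier}
Let $\Gamma=\langle Z\mid R\rangle$, let $\varphi\colon F\to\Fp$ be a
nonzero homomorphism vanishing on $R$, and let $\mu=\mu(\varphi)$.
The corresponding subgroup of index $p$ in $\Gamma$ has a
presentation $\langle Z'\mid R'\rangle$ in which $Z'$ is a basis of
$\ker\varphi$, the weight function defined by the numbers $W(z')$,
$z'\in Z'$, is the restriction of $W$, and for all $s\geq1$
\[
 W^s(Z')-1=(W^s(Z)-1)\,\sigma(\mu^s),\qquad
 W^s(R')\leq W^s(R)\,\sigma(\mu^s).
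\]
\end{prop}

\begin{proof}
Choose $z\in Z$ with $\varphi(z)\neq0$ and $W(z)=\mu$. Replace every
other generator $y$ with $\varphi(y)\neq0$ by an element
$yz^k\in\ker\varphi$, and give it the weight $W(y)$. Since
$W(z)\leq W(y)$, neither this substitution nor its inverse increases
weights, so the function $W$ is unchanged. We may therefore assume
that $\varphi(y)=0$ for all $y\neq z$.

For $f\in F$ put $f_0=f$ and $f_{j+1}=[f_j,z]$. The elements
$f_0,\dots,f_{p-1}$ generate the same subgroup as the conjugates
$z^{-j}fz^j$, $0\leq j<p$. By the Reidemeister--Schreier method we
can take
\[
 Z'=\{z^p\}\cup\{y_j: y\in Z\setminus\{z\},\ 0\leq j<p\},\qquad
 R'=\{r_j: r\in R,\ 0\leq j<p\}.
\]
The leading part of $z^p-1$ is $u_z^p$. That of $y_j-1$ is the
$j$-fold ring commutator of $u_y$ with $u_z$, so $W(y_j)=W(y)\mu^j$.
Together with (W1), this gives the two displayed formulas.

Order monomials by length and then lexicographically, with $u_z$ the
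smallest letter. The largest monomials in these leading parts are
$u_z^p$ and $u_yu_z^j$, $0\leq j<p$, and they freely generate a free
monoid. Hence the leading parts freely generate a free subalgebra. It
follows that substituting the series $z'-1$ for the variables
$u_{z'}$, $z'\in Z'$, preserves the weight of every series. This is
the claim about the weight function.
\end{proof}

\begin{prop}\label{prop:count}
Let $\beta>0$. If there are more generators than relators of weight
at least $\beta$, then some nonzero $\varphi\colon F\to\Fp$ with
$\mu(\varphi)\geq\beta$ vanishes on $R$. Groups of positive weighted
deficiency are infinite.
\end{prop}

\begin{proof}
By linear algebra, some nonzero $\varphi$ supported on the generators
of weight at least $\beta$ vanishes on the relators of weight at
least $\beta$. It vanishes on the other relators by (W3).

The number $W^1(R)$ is the integral over $\beta\in(0,1)$ of the
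number of relators of weight at least $\beta$, and similarly for $Z$.
So if $\df_1(Z,R)>0$, then the hypothesis holds for some $\beta$. By
Proposition~\ref{prop:schreier}, the group has a subgroup of index
$p$ that again has positive weighted deficiency, and this can be
repeated indefinitely.
\end{proof}

\section{Proofs for the groups of transvections}

We use the notation of Section~\ref{sec:def}, and write
$G=G(\mathbf m,\Lambda)$. All computations rest on one identity. Let
$i\neq l$, let $h$ be independent of $x_i$, and let $g$ be
independent of $x_i$ and $x_l$. Applying the four transvections one
after another, we find
\begin{equation}\label{eq:comm}
 [\tau_l(g),\tau_i(-h)]
 =\tau_i\bigl(h|_{x_l\mapsto x_l+g}-h\bigr).
\end{equation}

\begin{prop}\label{prop:T}
The group $G$ has property \textup{(T)}.
\end{prop}

\begin{proof}
Any two distinct elements of $\Z/5\Z$ can be named $i$ and $l$ in
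such a way that $l\in\{i+1,i+2\}$. Then $i\notin\{l+1,l+2\}$, so
\eqref{eq:comm} applies to all $\tau_l(g)\in Y_l$ and
$\tau_i(-h)\in Y_i$. Since $h$ is affine in $x_l$, their commutator
has the form $\tau_i(k)$, where $k$ depends neither on $x_i$ nor on
$x_l$. Such an element commutes with $Y_i$ and, by~\eqref{eq:comm},
with $Y_l$. Thus $\langle Y_i,Y_l\rangle$ is nilpotent of class at
most $2$. Proposition~\ref{prop:angle} applies with $d=5$ and
$\rho=1$, because $4/\sqrt p<1$.
\end{proof}

Let $\Pol$ be the smallest linear space of maps $V\times V\to V$ that
contains $x$, $y$, $e$, $\delta$ and is closed under pointwise
products and under $f\mapsto Lf$ for $L\in\Ops$. It contains $E$ and
consists of causal maps.

\begin{prop}\label{prop:all}
For every $f\in\Pol$ and all distinct $i,j,k$, the transvection
$\tau_i(f(x_j,x_k))$ belongs to $G$. The group $G$ is perfect.
\end{prop}

\begin{proof}
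Let $\Pol_0$ be the set of those $f\in\Pol$ for which the first claim
holds for all distinct $i,j,k$. It is closed under addition, so it is
a linear space over $\Fp$.

The elements $\tau_i(x_{i+1})$ act on $V^5$ as elementary matrices
over $\Fp$, and their iterated commutators give all other elementary
matrices. So $G$ contains $SL_5(\Fp)$, and in particular all even
permutations of the five coordinates. Since $\Alt(5)$ is
$3$-transitive, $E\subseteq\Pol_0$. Exchanging $j$ and $k$ shows that
$y\in\Pol_0$ as well.

Let $f,g\in\Pol_0$, both evaluated at $(x_j,x_k)$, and let $l,m$ be
the two indices different from $i,j,k$. Three applications
of~\eqref{eq:comm} give
\begin{gather*}
 [\tau_l(f),\tau_i(-Lx_l)]=\tau_i(Lf),\\
 [\tau_l(f),\tau_i(-x_lx_m)]=\tau_i(fx_m),\qquad
 [\tau_m(g),\tau_i(-fx_m)]=\tau_i(fg).
\end{gather*}
Hence $Lf\in\Pol_0$ for $L\in\Ops$, and $fg\in\Pol_0$. Therefore
$\Pol_0=\Pol$. The first formula, with the identity operator in place
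of $L$, shows that each generator of $G$ is a commutator in $G$.
\end{proof}

Put $U=\Fp^{I_0}$, so that $X_0=U^5$. Write $V=U\oplus V'$, where
$V'$ consists of the functions vanishing on $I_0$, and accordingly
$x=x^\circ+x'$. For $0\leq k<m_0$ we have
\[ P\bigl(\delta\cdot C^{m_0-k}x\bigr)=x_{(0,k)}\,e, \]
and the same holds for $y$. Every function on a finite vector space
over $\Fp$ is a polynomial in the coordinates. Hence
\begin{equation}\label{eq:scalars}
 \psi(x^\circ,y^\circ)\,e\in\Pol
 \quad\text{for every function }\psi\colon U\times U\to\Fp .
\end{equation}
This is the purpose of the running sum: it lets the first letter
switch a transvection on or off on all later levels.

\begin{prop}\label{prop:rooted}
The group $G$ contains the group $\Alt(X_0)$ of rooted automorphisms.
\end{prop}

\begin{proof}
Let $A\leq\Sym(X_0)$ be the group of rooted elements of $G$. Multiply
the maps~\eqref{eq:scalars} by the basis vectors $C^k\delta$ of $U$
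and apply Proposition~\ref{prop:all}. We see that $A$ contains every
permutation $u_i\mapsto u_i+\phi(u_j,u_k)$ of $U^5$, where $i,j,k$
are distinct and $\phi\colon U\times U\to U$ is arbitrary. In
particular, $A$ contains all translations and the group $SL(U^5)$, so
it is $2$-transitive.

Fix $0\neq w\in U$, and denote by $\chi_c\colon U\to\Fp$ the
indicator function of a point $c$. By~\eqref{eq:comm}, the commutator
of
\[
 u_1\mapsto u_1+\chi_0(u_3)\chi_0(u_4)w
 \quad\text{and}\quad
 u_0\mapsto u_0-\chi_w(u_1)\chi_0(u_2)w
\]
is the permutation
\[
 u_0\mapsto u_0+\bigl(\chi_0(u_1)-\chi_w(u_1)\bigr)
 \chi_0(u_2)\chi_0(u_3)\chi_0(u_4)w .
\]
Its support is $\{u: u_1\in\{0,w\},\ u_2=u_3=u_4=0\}$. In the same
way, $A$ contains a permutation with support
$\{u: u_3\in\{0,w\},\ u_0=u_1=u_4=0\}$. These supports have exactly
one common point, so the commutator of the two permutations is a
$3$-cycle. By Jordan's theorem, a primitive group containing a
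$3$-cycle contains the alternating group.
\end{proof}

Let $G_n\leq\Aut(\tree_n)$ be the group defined in the same way as
$G$, but from the sequence $(m_n,m_{n+1},\dots)$ and the restrictions
of the operators from $\Lambda$ to the corresponding factors. Thus
$G_0=G$.

\begin{prop}\label{prop:wreath}
For every $n\geq0$ we have $G_n=\Alt(X_n)\wr G_{n+1}$.
\end{prop}

\begin{proof}
It is enough to consider $n=0$. The group $G_1$ acts on $(V')^5$.
Denote by $e'$, $\delta'$, $E'$ and $Y_i'$ the objects used in its
definition. The operators from $\Ops$ preserve $V'$, and their
restrictions are the operators that define $G_1$.

For $u\in U$, the $V'$-components of $Su$ and $Pu$ are
$u_{(0,0)}\delta'$ and $u_{(0,0)}e'$, while level operators preserve
$U$. Also $(xy)'=x'y'$. Hence all sections of the elements of $Y_i$
lie in $Y_i'$. Their root permutations have odd order and are
therefore even. This proves that $G\leq\Alt(X_0)\wr G_1$.

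For $g\in G_1$ and $D\subseteq X_0$, let $g^{(D)}$ be the
automorphism that fixes the first level, has section $g$ at the
letters from $D$, and has trivial sections elsewhere. The space
$\Pol$ contains
\[
 e'=e-\sum_{k=0}^{m_0-1}C^k\delta,\qquad\delta'=S\delta,\qquad
 x'=e'x,\qquad y'=e'y .
\]
So it contains $f(x',y')$ for every $f\in E'$ and,
by~\eqref{eq:scalars}, also $\chi_0(x^\circ)f(x',y')$. By
Proposition~\ref{prop:all}, $g^{(D)}\in G$ for $g\in Y_i'$ and
$D=\{u: u_{i+1}=0\}$. Conjugating by the rooted group $\Alt(X_0)$, we
get the same for every set $D$ of size $|U|^4$. Since
$g\mapsto g^{(D)}$ is a homomorphism, $g^{(D)}\in G$ for all
$g\in G_1$ and all such $D$.

Given a letter $v$, choose sets $D_1$ and $D_2$ of size $|U|^4$ with
$D_1\cap D_2=\{v\}$. Then
\[ [g^{(D_1)},h^{(D_2)}]=[g,h]^{(\{v\})} \]
for all $g,h\in G_1$. The group $G_1$ is perfect, so $G$ contains
$G_1^{X_0}$. Together with Proposition~\ref{prop:rooted}, this gives
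the opposite inclusion.
\end{proof}

By Propositions~\ref{prop:layered}, \ref{prop:T}, \ref{prop:all}
and~\ref{prop:wreath}, every $G(\mathbf m,\Lambda)$ is a
just-infinite branch group with property~(T).

\begin{proof}[Proof of Theorem~\ref{thm:automaton}]
Take $m_n=1$ for all $n$ and $\Lambda=\varnothing$. Then $G$ is the
group of the automaton $\A_p$, and $G_1=G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:profinite}]
Part $(i)$ follows from property (T), since $G/\St_G(n)$ is the
$n$-fold iterated wreath product of $\Alt(X)$.

For $(ii)$ we use a group of the type introduced by
P.~M.~Neumann~\cite{Neu86}. Fix distinct letters $v_0,v_1,v_2\in X$.
For $a\in\Alt(X)$, let $\tilde a$ fix the first level and have
section $\tilde a$ at $v_0$, the rooted section $a$ at $v_1$, and
trivial sections elsewhere. Let $B$ be generated by the rooted group
$\Alt(X)$ and all $\tilde a$. It is generated by two copies of
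$\Alt(X)$, so it is perfect. Its generators form an automaton, and
each has at most two nontrivial sections on any level. Groups of such
bounded automata are amenable~\cite{BKN10}.

Conjugate $\tilde b$ by a rooted element so that its nontrivial
sections are $\tilde b$ at $v_2$ and $b$ at $v_1$. The commutator of
$\tilde a$ with this conjugate has section $[a,b]$ at $v_1$ and no
other nontrivial sections. Hence $B$ contains $a^{(\{v_1\})}$ for all
$a\in\Alt(X)$, and then also $\tilde a^{(\{v_0\})}$. It follows that
$B=\Alt(X)\wr B$. By Proposition~\ref{prop:layered}, $B$ and $G$ have
the same profinite completion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
By a theorem of Wilson~\cite{Wil80}, every countable residually
finite group embeds in a finitely generated residually finite group
$K$. Choose normal subgroups $K_n$ of finite index in $K$ with
trivial intersection, put $m_n=[K:K_n]$, and identify $I_n$ with
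$K/K_n$. Then $K$ acts faithfully on $V$ by level operators that
permute the coordinates.

In a finite symmetric group every element is conjugate to its
inverse. So, for every $k$ in a finite generating set of $K$, there
is an invertible level operator $q_k$ with $q_kk^{-1}q_k^{-1}=k$. Let
$\Lambda$ consist of all these $k^{\pm1}$ and $q_k^{\pm1}$, and let
$\mathcal R$ be the $\Fp$-algebra that they generate. By
Proposition~\ref{prop:all}, $G(\mathbf m,\Lambda)$ contains the group
$EL_5(\mathcal R)$ generated by the elementary matrices over
$\mathcal R$.

By Whitehead's lemma, $\diag(k,k^{-1},1,1,1)\in EL_5(\mathcal R)$.
The matrix $\diag(1,q_k,1,1,1)$ normalizes $EL_5(\mathcal R)$, so
this group contains $\diag(k,k,1,1,1)$ for every generator $k$. These
matrices generate a copy of $K$.
\end{proof}

\section{Proofs for the torsion groups}

Here $p$ is again an arbitrary prime. We first find relations that
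make a group finite when imposed on the whole group, but do little
harm when imposed on a suitable subgroup of finite index. Their
number will be exponential in a parameter $n$, while the deficiency
of the subgroup will grow faster than any exponential.

\begin{prop}\label{prop:split}
Let $\Gamma$ have positive weighted deficiency. There are a subgroup
$H$ of finite index in $\Gamma$ and a normal subgroup $N$ of $H$ such
that $H/N$ has positive weighted deficiency and the normal closure of
$N$ in $\Gamma$ has finite index.
\end{prop}

\begin{proof}
Let $\Gamma=\langle Z\mid R\rangle$ with $\df_1(Z,R)>0$. Since $Z$ is
finite and $W^t(R)\leq W^1(R)$ for $t\geq1$, we can fix numbers
$1<s<t$ with $\df_t(Z,R)>0$.

Let $0<\alpha<1$. Apply Proposition~\ref{prop:schreier} repeatedly,
as long as the current free group has a nonzero homomorphism
$\varphi$ to $\Fp$ that vanishes on the current relators and
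satisfies $\mu(\varphi)\geq\alpha$. Let $\mu_1,\mu_2,\dots$ be the
successive values of $\mu(\varphi)$. All weight functions that occur
are restrictions of $W$. Hence all free groups that occur contain
$F_\alpha$. For the same reason, a step with $\mu_j\geq\beta$ divides
the order of the image of the current free group in $F/F_\beta$ by
$p$. Thus, for every $\beta\in(0,1)$,
\begin{equation}\label{eq:steps}
 \#\{j:\mu_j\geq\beta\}\leq\log_p[F:F_\beta].
\end{equation}
Taking $\beta=\alpha$, we see that the process stops. It ends with a
subgroup $H=\langle Z_H\mid R_H\rangle$ of finite index in $\Gamma$.
Put $M(\alpha)=\sum_j\mu_j$. Since
$2^\mu\leq\sigma(\mu)\leq\exp((p-1)\mu)$ for $0\leq\mu\leq1$,
Proposition~\ref{prop:schreier} gives $\df_t(Z_H,R_H)>0$ and
\begin{align}
 \df_1(Z_H,R_H)&\geq2^{M(\alpha)}\df_1(Z,R),\label{eq:lower}\\
 W^s(Z_H)&\leq W^s(Z)\exp\Bigl((p-1)\sum_j\mu_j^s\Bigr).
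 \label{eq:upper}
\end{align}

We claim that
\begin{equation}\label{eq:fast}
 M(\alpha)/\log(1/\alpha)\to\infty\quad\text{as }\alpha\to0 .
\end{equation}
The process has stopped, so by Proposition~\ref{prop:count}, for
every $\beta\geq\alpha$, the family $R_H$ has at least as many
elements of weight at least $\beta$ as $Z_H$ has. Therefore the
generators of weight at least $\alpha$ contribute at most $W^t(R_H)$
to $W^t(Z_H)$. As $\df_t(Z_H,R_H)>0$, the generators of weight less
than $\alpha$ contribute more than $1$. For these generators
$W(z)^s\geq\alpha^{s-t}W(z)^t$, whence $W^s(Z_H)>\alpha^{s-t}$. Now
\eqref{eq:upper} and~\eqref{eq:steps} show that, for every
$\beta\in(0,1)$,
\[
 (t-s)\log(1/\alpha)\leq\log W^s(Z)
 +(p-1)\bigl(\log_p[F:F_\beta]+\beta^{s-1}M(\alpha)\bigr).
\]
So the lower limit of the ratio in~\eqref{eq:fast} is at least
$(t-s)\beta^{1-s}/(p-1)$. Letting $\beta\to0$ proves the claim.

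Let $\theta=\max_{z\in Z}W(z)$. For $n\geq2$, let $T_n$ consist of
all left-normed commutators of length $n$ in the elements of $Z$ and
all powers $z^{p^n}$, $z\in Z$. The group $\langle Z\mid T_n\rangle$
is nilpotent and generated by finitely many elements of finite order,
so it is finite. By (W1), the elements of $T_n$ have weight at most
$\theta^n$. Take $\alpha=\theta^{n-1}$. Then $T_n$ lies in
$F_\alpha$, and hence in the free group with basis $Z_H$. We have
$W^1(T_n)\leq2|Z|^n$. By~\eqref{eq:lower} and~\eqref{eq:fast}, this
is less than $\df_1(Z_H,R_H)$ when $n$ is large. For such $n$, let
$N$ be the normal closure in $H$ of the image of $T_n$. Then
$H/N=\langle Z_H\mid R_H\cup T_n\rangle$ has positive weighted
deficiency, and the normal closure of $N$ in $\Gamma$ has finite
index.
\end{proof}

The next proposition turns an infinite sequence of such pairs into a
branch structure.

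\begin{prop}[Branch quotients]\label{prop:quotient}
Let $G$ be a finitely generated torsion group. Suppose that
$H_0\geq H_1\geq\cdots$ are subgroups of finite index in $G$, and
$N_0\leq N_1\leq\cdots$ are subgroups such that, for every $k$,
\begin{enumerate}
\item[$(i)$] $N_k$ is a normal subgroup of infinite index in $H_k$;
\item[$(ii)$] the normal closure of $N_{k+1}$ in $H_k$ has finite
index.
\end{enumerate}
Then $G$ maps onto a just-infinite branch group.
\end{prop}

\begin{proof}
Let $C_k$ be the intersection of the conjugates of $N_k$ in $G$. The
$C_k$ form an ascending chain of normal subgroups of infinite index.
Subgroups of finite index in $G$ are finitely generated, so the union
of a chain of subgroups of infinite index has infinite index. By
Zorn's lemma, $G$ has a just-infinite quotient $J$ in which all $C_k$
have trivial image. We denote images in $J$ by bars.

Suppose that $J$ is not branch, and let $L_1\times\dots\times L_m$ be
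as in Theorem~\ref{thm:trichotomy}. Each $L_i$ is an infinite
finitely generated torsion group, so it has no nilpotent subgroup of
finite index. In particular, its center is trivial. Hence a normal
subgroup of the product that projects nontrivially to $L_j$ also
intersects $L_j$ nontrivially. A conjugate of $L_i$ is normal in the
product, and any two of its nontrivial normal subgroups intersect
nontrivially, so it lies in a single factor. Thus $G$ permutes the
factors by conjugation.

For $N\leq G$, let $\I(N)$ be the set of those $i$ for which $\bar N$
centralizes a subgroup of finite index in $L_i$. This assignment
reverses inclusions and commutes with the action of $G$.

We claim that $\I(N_k)$ is nonempty. Choose a normal subgroup $D$ of
finite index in $G$ such that $D\leq H_k$ and
$\bar D\leq L_1\times\dots\times L_m$. Let $\pi\colon D\to L_1$ be
the resulting projection. Its image is normal of finite index in
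$L_1$, so it is just-infinite. The group $N_k$ has finitely many
conjugates $M_1,\dots,M_r$, and $D$ normalizes each of them. The
iterated commutator of the groups $M_j\cap D$ lies in $C_k$, so the
iterated commutator of the normal subgroups $\pi(M_j\cap D)$ of
$\pi(D)$ is trivial. If all of them were nontrivial, their
intersection would be a nilpotent subgroup of finite index in $L_1$.
Hence $\pi(M_j\cap D)=1$ for some $j$.

Let $g\in\bar M_j$ and $1\neq l\in L_1\cap\bar D$. Since
$[D,M_j]\leq M_j\cap D$, the $L_1$-component of
$l^{-1}\cdot g^{-1}lg$ is trivial. The element $g^{-1}lg$ lies in a
single factor, so it is equal to $l$. Thus $1\in\I(M_j)$, and the
claim follows by conjugation.

The nonempty finite sets $\I(N_k)$ decrease, so
$\I(N_{k+1})=\I(N_k)$ for some $k$. By $(i)$, this set is invariant
under $H_k$. Take an index $i$ in it. Each of the finitely many
$H_k$-conjugates of $N_{k+1}$ centralizes a subgroup of finite index
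in $L_i$, and hence so does the group that they generate. By $(ii)$,
that group has finite index in $G$. Therefore $L_i$ has an abelian
subgroup of finite index, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GS}]
Let $\df_1(Z,R)>0$. As in Golod's construction, enumerate the
elements $f_1,f_2,\dots$ of $F$ and add relators $f_i^{p^{n_i}}$. By
(W1), the $n_i$ can be chosen so large that the deficiency stays
positive. We obtain a quotient $G$ that is a $p$-group of positive
weighted deficiency.

Put $H_0=G$ and $N_0=1$. Given that $H_k/N_k$ has positive weighted
deficiency, apply Proposition~\ref{prop:split} to it, and let
$H_{k+1}$ and $N_{k+1}$ be the preimages in $H_k$ of the two
subgroups obtained. All groups $H_k/N_k$ are infinite by
Proposition~\ref{prop:count}. By Proposition~\ref{prop:quotient}, $G$
maps onto a just-infinite branch group $J\leq\Aut(\tree)$, for some
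tree $\tree$.

It remains to make the tree $p$-ary. The stabilizers of the vertices
on a ray form a descending chain of subgroups of finite index in $J$,
and $\tree$ is the tree of their cosets. All finite quotients of $J$
are $p$-groups, so the chain can be refined to one in which each term
has index $p$ in the preceding one. The coset tree of the refined
chain is $p$-ary, and is obtained from $\tree$ by inserting levels.
The action of $J$ on it is faithful and level transitive. The product
of the rigid stabilizers on any of its levels contains the
corresponding product on a deeper level of $\tree$, so it has finite
index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
By Theorem~\ref{thm:GS}, it suffices to find a group with
property~(T) and positive weighted deficiency with respect to $p$. We
use a variant of the examples from~\cite{Ers08,EJ10}, with a rank
condition that makes it work for all primes.

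There are at most $p^{1600}$ matrices of size $100\times100$ and rank
at most $8$ over $\Fp$, since each is the product of a $100\times8$
matrix and an $8\times100$ matrix. A given nonzero matrix is
orthogonal to $1600$ independent uniformly random matrices with
probability $p^{-1600}$. Hence there are matrices
$\zeta^1,\dots,\zeta^{1600}$ such that every nonzero matrix $\omega$
with $\sum_{k,l}\zeta^\nu_{kl}\omega_{kl}=0$ for all $\nu$ has rank
at least $9$.

Let $\Gamma$ have generators $z_{i,k}$, where $1\leq i\leq20$ and
$1\leq k\leq100$, each of weight $10^{-3}$. Its relators are listed
in the following table, in which $i<j$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
Relators & Number & Weight at most\\
\hline
$z_{i,k}^p$ & $2000$ & $10^{-6}$\\
$[z_{i,k},z_{i,l}]$, \ $k<l$ & $20\cdot4950$ & $10^{-6}$\\
$\prod_{k,l}[z_{i,k},z_{j,l}]^{\zeta^\nu_{kl}}$
 & $190\cdot1600$ & $10^{-6}$\\
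$[[z_{i,k},z_{j,l}],z_{h,m}]$, \ $h\in\{i,j\}$
 & $190\cdot2\cdot10^6$ & $10^{-9}$\\
\hline
\end{tabular}
\end{center}

The total weight of the relators is at most $0.405+0.38=0.785$, and
that of the generators is $2$. So $\Gamma$ has positive weighted
deficiency.

The subgroups $Y_i=\langle z_{i,1},\dots,z_{i,100}\rangle$ are
elementary abelian, and any two of them generate a nilpotent group of
class at most $2$. By the third family of relators, the matrix of any
form $\chi([a,b])$ on $Y_i\times Y_j$ is orthogonal to all
$\zeta^\nu$, so it is zero or has rank at least $9$. Since
$19\,p^{-9/2}\leq19/\sqrt{512}<1$, Proposition~\ref{prop:angle} shows
that $\Gamma$ has property~(T).
\end{proof}

\end{document}
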